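\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\wt}{\mathbf{w}}
\newcommand{\ve}{\varepsilon}
\newcommand{\tb}{\underline{\theta}}
\newcommand{\ttb}{\underline{\tilde\theta}}
\newcommand{\ua}{\underline{a}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
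\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Intersections of positive dimension are stable]{Intersections of conformal regular Cantor sets with positive dimension are stable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for an open and dense set of pairs $K,K'$ of smooth conformal regular Cantor sets in $\R^n$, $n=1,2$, and for every $C^1$ diffeomorphism $h$, the set $h(K)\cap K'$ either has Assouad dimension zero or is a stable intersection of Hausdorff dimension exactly $HD(K)+HD(K')-n$. The hypothesis on the pair is an explicit condition on its limit geometries. The result contains the density of stable intersections, due to Moreira and Yoccoz in the line and to Ara\'ujo, Moreira and Zamudio in the plane. For these pairs it also turns Furstenberg's intersection inequality into an exact alternative. The proof is a measure rigidity argument in the spirit of Ratner.
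\end{abstract}

\maketitle

\section{Introduction}

This paper describes all the intersections of a generic pair of dynamically defined Cantor sets, in the real line and in the complex plane. By \cite{MY} and \cite{AMZ}, some translates of such a pair intersect stably when the dimensions are large. We show that \emph{every} intersection of positive dimension is stable, and that its dimension can take only one value. Throughout, $\K$ is $\R$ or $\C$ and $n=\dim_\R\K$. Here is a first version of the result.

\begin{theorem}\label{thm:main0}
There is an open and dense set of pairs $(K,K')$ of smooth conformal regular Cantor sets in $\K$ with the following property. For every $C^1$ diffeomorphism $h$ defined near $K$, one of two cases occurs:
\begin{enumerate}[label=(\roman*)]
\item $h(K)\cap K'$ is empty or has Assouad dimension zero;
\item $HD(h(K)\cap K')=HD(K)+HD(K')-n>0$, and the intersection is stable.
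\end{enumerate}
If $HD(K)+HD(K')>n$, the set of $\lambda\in\K$ for which $h+\lambda$ satisfies {\rm(ii)} is open, and it is dense in $K'-h(K)$.
\end{theorem}

Stable intersections of Cantor sets are the mechanism behind persistent homoclinic tangencies. They were used by Newhouse \cite{N} on surfaces and by Buzzard \cite{B} in $\C^2$. Palis conjectured that the difference of two generic regular Cantor sets has measure zero or contains an interval (see \cite{PT}). Moreira and Yoccoz \cite{MY} proved this by constructing stable intersections. Ara\'ujo, Moreira and Zamudio \cite{AMZ} obtained the complex version, building on \cite{AM} and \cite{MZ}. Both proofs select the Cantor set at random, so they do not decide whether a given pair, or a given intersection, is stable. For a given nonlinear pair in the line with dimension sum above one, Algom, Rodriguez Hertz and Wang \cite{ARW} recently proved that the difference has positive measure.

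A second line of work concerns the size of the intersection. The expected dimension $HD(K)+HD(K')-n$ comes from the theorems of Marstrand and Mattila on typical positions \cite{Mat}. Furstenberg \cite{F1} conjectured that, for sets invariant under multiplication by independent integers, no position exceeds the maximum of this number and zero. Shmerkin \cite{S} and Wu \cite{W} proved this. Theorem \ref{thm:main0} gives the same upper bound for generic nonlinear pairs, and it excludes all intermediate values. The diffeomorphism $h$ is arbitrary, and in the plane it need not be conformal.

Our proof uses no random perturbation, scale recurrence lemma or projection theorem. We magnify $K\times K'$ along the graph of $h$ and record the offsets of its small pieces from the graph. If the graph meets many pieces, two of them have almost the same surroundings. Nonlinearity makes these surroundings drift apart polynomially, and this forces the offsets to be uniformly distributed. Uniform offsets guarantee that the graph meets the expected number of pieces at the next scale, so the argument can be repeated forever.

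Polynomial drift is Ratner's method \cite{R}. Its versions for fractal sets of return times, due to Lindenstrauss \cite{L}, Mohammadi and Oh \cite{MO}, and McMullen, Mohammadi and Oh \cite{MMO}, were our models. The space of magnifications comes from Bedford and Fisher \cite{BF} and Furstenberg \cite{F2}. Our invariance condition is the mass transport principle (see \cite{AL}). The hypothesis on the pair is a relative of the separation of the dual system introduced by B\'ar\'any, Kolossv\'ary and Troscheit \cite{BKT}. The last step produces a recurrent set in the sense of \cite{MY}.

Section \ref{sec:def} fixes the notation and states Theorems \ref{thm:main} and \ref{thm:generic}, which together imply Theorem \ref{thm:main0}. Section \ref{sec:scen} introduces sceneries and balanced measures. Section \ref{sec:proof} proves Theorem \ref{thm:main} assuming Proposition \ref{prop:drift}, whose proof occupies Section \ref{sec:drift}. Section \ref{sec:generic} proves Theorem \ref{thm:generic}.

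\section{Notation and preliminaries}\label{sec:def}

\subsection{Notations}
\begin{itemize}
\item A \emph{subspace} is a real linear subspace of $\K^2$. For a subspace $P$, we write $\pi$ for the orthogonal projection onto $P^\perp$.
\item $HD$ is Hausdorff dimension and $AD$ is Assouad dimension. Thus $AD(E)$ is the infimum of the $\beta$ such that the part of $E$ in any ball of radius $R$ is covered by $O((R/\rho)^\beta)$ balls of radius $\rho\le R$. We have $HD\le AD$, and we set $AD(\emptyset)=0$.
\item For a pair $(K,K')$ we put $d=HD(K)$, $d'=HD(K')$, $D=d+d'$ and $b=D-n$.
\item We fix a compact family $\LL$ of graphs $L=\{(x,Ux)\}$ of invertible real linear maps $U$ of $\K$. We write $\Pi_L(x,y)=Ux-y$.
\item The constants in $\lesssim$, $\approx$ and $O(\cdot)$ depend only on $K,K'$ and $\LL$, unless we say otherwise.
\end{itemize}

\subsection{Conformal regular Cantor sets and limit geometries}
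We follow \cite[\S2]{AMZ}. A \emph{conformal regular Cantor set} $K\subset\K$ is the maximal invariant set of an expanding $C^{1+\alpha}$ map $g$. The map has a mixing Markov partition into disjoint compact pieces $G(a)$, $a\in\A$, and $Dg(x)$ is multiplication by an element of $\K$ for $x\in K$. We write $K(a)=K\cap G(a)$ and fix base points $c_a\in K(a)$. An admissible word $\ua=(a_0,\dots,a_m)$ defines an inverse branch $f_{\ua}$ of $g^m$, on a fixed neighbourhood of $G(a_m)$. Near $K$, the inverse branches of $g$ contract by a factor smaller than some $\mu^{-1}<1$. Two Cantor sets of the same type are close if their pieces and their maps are close.

A \emph{past} is an admissible sequence $\tb=(\dots,\theta_{-1},\theta_0)$. Compose $f_{(\theta_{-m},\dots,\theta_0)}$ with the $\K$-affine map that gives it value $0$ and derivative $1$ at $c_{\theta_0}$. As $m\to\infty$, these maps converge to the \emph{limit geometry} $k^{\tb}$. We use the following standard facts (\cite[\S\S2.3--2.4]{AMZ}, \cite{AM}, \cite{MY}).
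\begin{enumerate}[label=(L\arabic*)]
\item The convergence holds in $C^1$, uniformly in $\tb$ and in a $C^{1+\alpha}$ neighbourhood of $K$. The derivative of $k^{\tb}$ is conformal on $K(\theta_0)$.
\item $k^{\tb}\circ f_{\ua}=F\circ k^{\tb\ua}$ for some $\K$-affine map $F$.
\item If $g$ is $C^\infty$, the convergence holds in every $C^i$, uniformly in $\tb$ and near $K$. Pasts with the same last $m$ letters give limit geometries at $C^i$ distance $O_i(\mu^{-m})$.
\end{enumerate}
We call $K$ \emph{smooth} if $g$ is $C^\infty$ and, when $\K=\C$, no set $k^{\tb}(K(\theta_0))$ lies in a real line. The last condition says that $K$ is non-essentially real, as is also assumed in \cite{AMZ}. Smooth Cantor sets carry the $C^\infty$ topology.

\subsection{Separated pairs}
Let $K$ be smooth. For $x\in K(\theta_0)$ put $k^{\tb}_x=(k^{\tb}-k^{\tb}(x))/Dk^{\tb}(x)$. A \emph{transition map} of $K$ is a map
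\[
\phi=k_x^{\ttb}\circ(k_x^{\tb})^{-1},\qquad \theta_0=\tilde\theta_0,\quad\theta_{-1}\ne\tilde\theta_{-1}.
\]
It is defined on a fixed ball around $0$, with $\phi(0)=0$ and $D\phi(0)=1$. Let $\JJ(K)$ be the set of all real sequences
\[
c_i=\frac{d^i}{d\tau^i}\Big|_{\tau=0}\re\big(a\,\phi(\tau u)\big),\qquad i\ge2,
\]
where $\phi$ is a transition map and $a,u\in\K$ have modulus one. This set is compact in the product topology, and it is symmetric under $c\mapsto-c$.

\begin{definition}
A pair $(K,K')$ of smooth Cantor sets is \emph{separated} if $0\notin\JJ(K)\cup\JJ(K')$ and there are no $c\in\JJ(K)$, $c'\in\JJ(K')$ and $\sigma,\kappa>0$ with $c_i=\sigma\kappa^ic_i'$ for all $i\ge2$.
\end{definition}

In words, both sets are nonlinear and they do not share any nonlinearity. Some condition of this kind is necessary, as $K=K'$ and $h=\mathrm{Id}$ show. Affine sets and pairs of M\"obius sets are not separated, and we do not claim Theorem \ref{thm:main0} for them.

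\begin{remark}
The condition can be checked in examples. Let $K$ be the set of numbers whose continued fraction digits lie in a given finite set with at least two elements. Let $K'$ be the Julia set of $g(x)=x^2-t$, with $t\ge6$. Then $(K,K')$ is separated.

Indeed, the limit geometries of $K$ are M\"obius maps with poles $-[\theta_{-1};\theta_{-2},\dots]$. So its transition maps are M\"obius and not affine. For $K'$, the function $N=k''/k'$ satisfies
\[
N^{\tb}(x)=-\frac1{2(x+t)}\pm\frac{N^{(\dots,\theta_{-1})}(\pm\sqrt{x+t})}{2\sqrt{x+t}},
\]
with the sign given by $\theta_{-1}$. If $m=\min_{K'}(x+t)$, then $m\ge3$ and $\sqrt{x+t}\le m$ on $K'$. Hence $|N|<1/m$, and then $N<0$. It follows that $\phi''(0)\neq0$ for every transition map $\phi$ of $K'$. A relation $c_i=\sigma\kappa^ic_i'$ would make $\phi$ a rational function with a finite pole. By (L2), the maps $(k_x^{\tb})^{-1}$ extend to entire functions which factor through every iterate of $g$, so they are transcendental. Therefore the identity $(k_x^{\tb})^{-1}=(k_x^{\ttb})^{-1}\circ\phi$ excludes such a pole.
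\end{remark}

\subsection{Main theorems}
Consider triples $\tau=(\tilde K,\tilde K',\tilde h)$ formed by two conformal regular Cantor sets and a $C^1$ diffeomorphism defined near $\tilde K$. Put
\[
I(\tau)=\{(x,y)\in\tilde K\times\tilde K':y=\tilde h(x)\}.
\]
This set is bi-Lipschitz equivalent to $\tilde h(\tilde K)\cap\tilde K'$. The intersection of $h(K)$ and $K'$ is \emph{stable} if, for every $\alpha\in(0,1)$, we have $I(\tau)\ne\emptyset$ on a $C^{1+\alpha}\times C^{1+\alpha}\times C^1$ neighbourhood of $(K,K',h)$. Our main theorem also covers the nearby Cantor sets of low regularity.

\begin{theorem}\label{thm:main}
Let $(K,K')$ be separated and let $h$ be a $C^1$ diffeomorphism defined near $K$. For all $\alpha\in(0,1)$ and $\ve>0$, the triple $(K,K',h)$ has a $C^{1+\alpha}\times C^{1+\alpha}\times C^1$ neighbourhood $\UU$ in which every $\tau$ satisfies one of the following:
\begin{enumerate}[label=(\roman*)]
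\item $AD(I(\tau))\le\ve$;
\item $b>0$, and every $\tau'$ close enough to $\tau$ satisfies $I(\tau')\neq\emptyset$ and
\[
b-\ve\le HD(I(\tau'))\le AD(I(\tau'))\le b+\ve.
\]
\end{enumerate}
Moreover, if $b>0$, $\tau=(\tilde K,\tilde K',\tilde h)\in\UU$ and $I(\tau)\ne\emptyset$, then $(\tilde K,\tilde K',\tilde h+\lambda)$ satisfies {\rm(ii)} for some arbitrarily small $\lambda$.
\end{theorem}

\begin{theorem}\label{thm:generic}
The separated pairs contain an open and dense subset of the space of pairs of smooth conformal regular Cantor sets of given types.
\end{theorem}

Theorem \ref{thm:main0} follows by applying Theorem \ref{thm:main} to the triples $(K,K',h+\lambda)$ themselves and letting $\ve\to0$. From now until the end of Section \ref{sec:drift}, we fix a separated pair $(K,K')$.

\section{Sceneries and balanced measures}\label{sec:scen}

\subsection{Sceneries}
A \emph{chart} of $K$ is a map $\chi=A\circ k^{\tb}$ with $A$ an invertible $\K$-affine map. It has \emph{past} $\tb$, \emph{size} $|DA|$, \emph{piece} $\chi(K(\theta_0))$ and \emph{marked point} $\chi(c_{\theta_0})$. By (L2), the maps $\chi\circ f_{\ua}$ are charts, which we call the descendants of $\chi$. Each chart has exactly one ancestor in every generation.

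The union $X$ of the pieces of all ancestors of $\chi$ is a \emph{scenery}. The ancestors and their descendants are the \emph{charts of $X$}. Bounded distortion gives the following facts. A chart and its parent have comparable sizes, and sizes grow exponentially along ancestors. The diameter of a piece is comparable to its size. Its distance to the rest of $X$ is at least a constant times its size.

Let $\MM$ consist of the zero measure and the measures $\mathcal H^d|_X\times\mathcal H^{d'}|_{X'}$, where $X$ and $X'$ are sceneries of $K$ and $K'$. Every $\eta\in\MM$ is Ahlfors regular:
\[
\eta(B(z,R))\approx R^D\qquad(z\in\supp\eta,\ R>0).
\]
We write $\eta+z$ for the translate of $\eta$ by $z$. Translations act on $\MM$, and so do dilations, normalized so that Hausdorff measures go to Hausdorff measures.

The space $\MM$ is compact in the vague topology. To see this, choose charts of size about one near the origin, and pass to a subsequence along which their pasts and affine parts converge. Convergence in $\MM$ is equivalent to local Hausdorff convergence of the supports. The same argument, with (L1), gives:
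\begin{enumerate}[label=(L4)]
\item If $(K_j,K_j')\to(K,K')$ in $C^{1+\alpha}$, $z_j\in\K^2$ and $\rho_j\to0$, then a subsequence of $\rho_j^{-1}(K_j\times K_j'-z_j)$ converges to the support of an element of $\MM$.
\end{enumerate}

An \emph{$R$-cell} of $\eta$ is a class of points of $\supp\eta$ that can be joined inside $\supp\eta$ by steps of length at most $R$. Since pieces are isolated, an $R$-cell has diameter at most $C_0R$, for a constant $C_0\ge1$. Its measure is $\approx R^D$.

\subsection{Growth along a subspace}
Let $M$ be a subspace. A set $\XX\subset\MM$ is \emph{$M$-invariant} if it is closed, contains a non-zero measure, and is invariant under dilations about $0$ and translations by $M$. For a subspace $P\subset M$ put
\[
N_P(R)=\sup_{\eta\in\XX}\eta\{z:|z|\le R,\ |\pi z|\le1\},\qquad \beta(\XX,P)=\lim_{R\to\infty}\frac{\log N_P(R)}{\log R}.
\]
We call $\beta(\XX,P)$ the \emph{growth} of $\XX$ along $P$.

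\begin{lemma}\label{lem:growth}
Let $\XX$ be $M$-invariant, and let $P$ range over subspaces of $M$.
\begin{enumerate}[label=(\alph*)]
\item The limit exists, and $N_P(R)\gtrsim R^{\beta(\XX,P)}$ for $R\ge1$.
\item The growth is upper semicontinuous in $P$. Suppose it is at most $\beta$ on a compact family of subspaces. For $P$ in this family, $\eta\in\XX$, $p\in M$ and $R\ge\rho$, the points of $\supp\eta\cap B(p,R)$ within $\rho$ of $p+P$ are covered by $C(R/\rho)^{\beta+\ve}$ balls of radius $\rho$. Here $C$ depends only on $\XX$, the family and $\ve>0$.
\item $\beta(\XX,P)\le\dim P$, and $\beta(\XX,P)\le\beta(\XX,P+V)\le\beta(\XX,P)+1$ for every line $V\subset M$.
\item If $M=\K^2$, then $\beta(\XX,\K^2)=D$. Also $\beta(\MM,P)<D$ for every proper subspace $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Ahlfors regularity and dilation invariance, $N_P(R)$ is comparable to the largest number of unit balls needed to cover the part of a support lying in the tube. Cover a tube of length $RR'$ first by balls of radius about $R'$ centred on $P$, and then by unit balls. This gives $N_P(RR')\lesssim N_P(R)N_P(R')$, and (a) follows.

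The same inequality holds for the supremum of $N_P$ over any family of subspaces. For fixed $R$, the supremum over a small neighbourhood of $P$ is $\lesssim N_P(R)$. Taking $R$ large, we see that this supremum has exponent at most $\beta(\XX,P)+\ve$. This gives (b). Part (c) follows by covering tubes with balls or with parallel tubes.

The first statement of (d) is Ahlfors regularity. No product of two pieces lies in an affine hyperplane, since pieces are infinite and, in $\C$, are not contained in lines. By compactness there is $c>0$ such that, for any affine hyperplane $H$, every $R$-cell contains a point at distance at least $cR$ from $H$. So a fixed proportion of the mass of each $R$-cell lies in $c'R$-cells that stay at distance more than $c'R$ from $H$, for some $c'>0$. Iterating this gives $\beta(\MM,P)<D$.
\end{proof}

\subsection{Balanced measures}
Let $\MM_0$ be the compact set of those $\xi\in\MM$ whose support contains $0$. We think of $(\xi,t)\in\MM_0\times P^\perp$ as the measure $\xi+t$, seen from a root at offset $t$ from $P$. Moving the root to $z\in\supp\xi$ gives $(\xi-z,t+\pi z)$.

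\begin{definition}
A non-zero Radon measure $\nu$ on $\MM_0\times P^\perp$ is \emph{balanced} if, for every Borel function $F\ge0$,
\begin{equation}\label{eq:mtp}
\iint F(\xi,t,z)\,d\xi(z)\,d\nu(\xi,t)=\iint F(\xi-z,t+\pi z,-z)\,d\xi(z)\,d\nu(\xi,t).
\end{equation}
It is \emph{carried by} $\XX$ if $\xi+t\in\XX$ almost everywhere. It is \emph{ergodic} if every Borel set invariant under moving the root is null or conull. Its \emph{exponent} is
\[
\ex(\nu)=\limsup_{R\to\infty}\frac{\log\nu\{|t|\le R\}}{\log R}.
\]
We consider only measures with $\ex(\nu)<D$.
\end{definition}

For a bounded set $Y$, let $\nu_{\eta,Y}$ be the image of $\eta|_Y$ under $y\mapsto(\eta-y,\pi y)$. If $Y$ is a union of $R$-cells, Fubini's theorem shows that $\nu_{\eta,Y}$ satisfies \eqref{eq:mtp} whenever $F$ vanishes for $|z|>R$. Hence every non-zero vague limit of multiples of such measures, with $R\to\infty$, satisfies \eqref{eq:mtp}. One may replace $\pi$ by any linear surjection with kernel $P$, and in this limit statement the surjections may vary in a convergent sequence.

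Let $W$ be the $R$-cell of $\xi$ containing $0$. Apply \eqref{eq:mtp} to $F(\xi,t)1_W(z)/\xi(W)$. This gives
\begin{equation}\label{eq:cell}
\int F\,d\nu=\int\frac1{\xi(W)}\int_WF(\xi-z,t+\pi z)\,d\xi(z)\,d\nu(\xi,t).
\end{equation}
We fix the weight $\omega(t)=(1+|t|)^{-D}$, which is $\nu$-integrable.

\begin{lemma}\label{lem:bal}
Let $\XX$ be $P$-invariant and let $\nu$ be balanced.
\begin{enumerate}[label=(\alph*)]
\item If $0<\beta(\XX,P)<D$, then $\XX$ carries a balanced measure of exponent at most $D-\beta(\XX,P)$.
\item $\nu$ is an integral of ergodic balanced measures of exponent at most $\ex(\nu)$. They are carried by $\XX$ if $\nu$ is.
\item For almost every $(\xi,t)$ there is $t_0$ such that the $R$-cell $W$ of $\eta=\xi+t$ containing $t$ satisfies
\[
\eta(W\cap\{|\pi|\le t_0\})\ge R^{D-\ex(\nu)-o(1)}\qquad(R\to\infty).
\]
In particular, $\beta(\XX,P)\ge D-\ex(\nu)$ if $\nu$ is carried by $\XX$.
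\item Suppose $\nu$ is invariant under translation of $t$ along a line $V\subset P^\perp$. Then $\nu=\bar\nu\times\mathrm{Leb}_V$, where $\bar\nu$ is balanced for $P+V$ and $\ex(\bar\nu)\le\ex(\nu)-1$. If $\nu$ is carried by $\XX$, then $\bar\nu$ is carried by
\[
\XX_V=\{\eta:\eta+v\in\XX\text{ for all }v\in V\}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Put $\beta=\beta(\XX,P)$. By Lemma \ref{lem:growth}(a) there are $R_j\to\infty$, $\eta_j\in\XX$ and $R_j$-cells $W_j$ such that $m_j(u)=\eta_j(W_j\cap\{|\pi|\le u\})$ satisfies $m_j(1)\gtrsim R_j^\beta$. Put $A_j=D-\beta+(\log R_j)^{-1/2}$. Choose $u_j\ge1$ maximizing $m_j(u)u^{-A_j}$ over $u\ge1$, up to a factor $2$. Since $m_j\lesssim R_j^D$, we have $u_j^{A_j}\lesssim R_j^{D-\beta}$, and so $R_j/u_j\to\infty$. Dilate by $1/u_j$, and normalize $\nu_{\eta_j,W_j}$ to give mass one to $\{|t|\le1\}$. The mass of $\{|t|\le u\}$ is then at most $2u^{A_j}$ for $u\ge1$. Any limit has the required properties.

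(b) The solutions of \eqref{eq:mtp} with $\int\omega\,d\nu\le1$ form a compact metrizable convex set. Its non-zero extreme points are ergodic, because restriction to an invariant set preserves \eqref{eq:mtp}. Apply Choquet's theorem. For each rational $A>\ex(\nu)$, the finiteness of $\int(1+|t|)^{-A}d\nu$ passes to almost every component.

(c) Fix an integer $t_0$ and let $m_R$ be the mass in question. By \eqref{eq:cell},
\[
\int_{|t|\le t_0}m_R^{-1}\,d\nu\lesssim R^{-D}\,\nu\{|t|\le t_0+C_0R\}.
\]
Apply the Borel--Cantelli lemma along $R=2^j$.

(d) The product form and the bound on the exponent are immediate. To check \eqref{eq:mtp} for $\bar\nu$, multiply $F$ by an integrable function of the $V$-component of $t$. The last statement holds because $\supp\nu$ is invariant under $V$ and $\XX$ is closed.
\end{proof}

Call a subspace $P$ \emph{admissible} if $P\cap L\ne0$ and $P+L\ne\K^2$ for some $L\in\LL$. The following proposition is the only step of the proof of Theorem \ref{thm:main} that uses the separation of the pair.

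\begin{proposition}\label{prop:drift}
Let $0\le\beta'<\beta<D$. There is $\ve>0$, depending only on $\beta,\beta',K,K'$ and $\LL$, with the following property. Let $P$ be admissible and let $\XX$ be $P$-invariant. Suppose that $\beta(\XX,P)\le\beta$, and that $\beta(\XX,P')\le\beta'$ for all proper subspaces $P'$ of $P$. Then every ergodic balanced measure $\nu$ carried by $\XX$ with $\ex(\nu)\le D-\beta+\ve$ is invariant under translation of $t$ along some line.
\end{proposition}

\section{Proof of theorem \ref{thm:main}}\label{sec:proof}

\subsection{Positive growth is maximal}

\begin{proposition}\label{prop:max}
Let $M$ contain some $L\in\LL$, and let $\XX$ be $M$-invariant with $\beta(\XX,M)>\dim M-n$. Then $\beta(\XX,M)=D-\codim M$, and every proper subspace of $M$ has strictly smaller growth.
\end{proposition}

For $M=L$, this says that the growth is either $0$ or $b$.

\begin{proof}
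We use induction on $\codim M$. The case $M=\K^2$ is Lemma \ref{lem:growth}(d). Otherwise put $\beta=\beta(\XX,M)$, so that $0<\beta<D$. Choose $P\subset M$ of least dimension with $\beta(\XX,P)=\beta$. By semicontinuity, its proper subspaces have growth at most some $\beta'<\beta$. Since $\dim P\ge\beta>\dim M-n$, we have $P\cap L\ne0$. So $P$ is admissible.

By Lemma \ref{lem:bal}(a,b), the set $\XX$ carries an ergodic balanced measure for $P$ of exponent at most $D-\beta$. By Proposition \ref{prop:drift}, this measure is invariant along a line $V$. The set $\XX_V\subset\XX$ is $(M+V)$-invariant, and Lemma \ref{lem:bal}(c,d) gives $\beta(\XX_V,P+V)\ge\beta+1$. In particular $V\not\subset M$. By Lemma \ref{lem:growth}(c),
\[
\beta+1\le\beta(\XX_V,P+V)\le\beta(\XX_V,M+V)\le\beta+1.
\]
Thus the induction hypothesis applies to $\XX_V$ and $M+V$. It gives $\beta+1=D-\codim M+1$ and $P+V=M+V$. Hence $P=M$.
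\end{proof}

\begin{proposition}\label{prop:liouville}
Suppose $b>0$. There is $\ve_0\in(0,b)$ such that, for every $L\in\LL$, every balanced measure for $L$ of exponent at most $n+\ve_0$ is invariant under all translations of $t$.
\end{proposition}

\begin{proof}
Let $M\supset L$ have codimension $c\ge1$. Lemma \ref{lem:growth}(c,d) gives $\beta(\MM,M)\ge D-c>\dim M-n$. By Proposition \ref{prop:max}, we have $\beta(\MM,M)=D-c$, and proper subspaces have smaller growth. By semicontinuity and compactness, the gap is uniform in $L$ and $M$. So Proposition \ref{prop:drift} applies to all these $M$, with $\XX=\MM$ and a common value $\ve=\ve_0<b$.

We show by induction on $c$ that balanced measures for $M$ of exponent at most $c+\ve_0$ are invariant under all translations. The case $c=0$ is trivial. For $c\ge1$ we may assume, by Lemma \ref{lem:bal}(b), that the measure is ergodic. It is then invariant along a line $V$. Its quotient has exponent at most $c-1+\ve_0$, so the induction hypothesis applies to the quotient.
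\end{proof}

\subsection{The recurrent set}
Suppose $b>0$. We fix a small number $s>0$, depending only on $K,K'$ and $\LL$.

\begin{definition}
Let $E\subset\K^2$ be closed, and let $\Phi$ be a $\K$-valued function with $\Phi(z)=0$. The pair $(z,\rho)$ is \emph{rich} for $(E,\Phi)$ if there are at least $s^{-b+\ve_0/4}$ points $z_i\in E$ with
\[
|z_i-z|<\rho,\qquad|\Phi(z_i)|<s\rho,\qquad|z_i-z_{i'}|>s\rho\quad(i\ne i').
\]
It is \emph{weakly rich} if this holds with non-strict inequalities.
\end{definition}

Richness is an open condition, and weak richness is a closed one. Put $C_2=C_0+3$.

\begin{proposition}\label{prop:rec}
If $s$ is small enough, then for every $\ve>0$ all sufficiently small $u>0$ have the following property. Let $\eta\in\MM$ and $L\in\LL$, and let $(0,1)$ be weakly rich for $(\supp\eta,\Pi_L)$. Then there are more than $u^{-b+\ve}$ rich pairs $(p_i,u)$ with $|p_i|<C_2$ and $|p_i-p_{i'}|>10C_2u$ for $i\neq i'$.
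\end{proposition}

\begin{proof}
Let $W$ be the union of the $1$-cells meeting $\overline B(0,2)$, and put $m(u)=\eta(W\cap\{|\Pi_L|\le u\})$. Call $u$ a \emph{record} if $m(u)>0$ and $m(2^ju)\le2^{j(n+\ve_0)}m(u)$ for all $j\ge0$. We claim that, for each $a>0$,
\begin{equation}\label{eq:ratio}
m(au)/m(u)\longrightarrow a^n
\end{equation}
as $u\to0$ along records, uniformly in $\eta$ and $L$. Indeed, take a sequence of such data. Dilate by $1/u$, and normalize $\nu_{\eta,W}$ to give mass one to $\{|t|\le1\}$. Every limit is balanced and has exponent at most $n+\ve_0$. By Proposition \ref{prop:liouville}, its $t$-marginal is a multiple of Lebesgue measure. This proves the claim.

Consequently there is $u_0>0$ such that $m(u)\le2^{n+\ve_0}m(u/2)$ for every record $u\le u_0$. For such $u$, the number $u/2$ is again a record.

Weak richness gives $m(Cs)\gtrsim s^{n+\ve_0/4}$ for a constant $C$. Among the numbers $u=2^jCs$ with $j\ge0$, one that maximizes $m(u)u^{-n-\ve_0}$ is a record. The maximum is $\gtrsim s^{-3\ve_0/4}$, and $m\lesssim1$. So this record is at most $u_0$ if $s$ is small. It follows that $2^{-j}Cs$ is a record for every $j\ge0$. Therefore \eqref{eq:ratio} holds as $u\to0$ through all real values, and $m(u)\ge u^{n+\ve/2}$ for small $u$. Both statements are uniform over the weakly rich data.

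Now let $u$ be small in terms of $s$ and $\ve$. Take a maximal $u/4$-separated set of points $p\in L$ such that $B(p,u/2)$ meets $W$. By \eqref{eq:ratio} and Ahlfors regularity, it has $\lesssim u^{-D}m(u)$ elements. The balls $B(p,u/2)$ cover the set $W'=W\cap\{|\Pi_L|\le su/2\}$, which has measure $\gtrsim s^nm(u)$.

The balls with $\eta(W'\cap B(p,u/2))<s^{n+\ve_0/8}u^D$ carry less than half of this measure, because $s$ is small. So there are $\gtrsim s^nu^{-D}m(u)\ge s^nu^{-b+\ve/2}$ other balls. Each of them contains $\gtrsim s^{-b+\ve_0/8}$ points of $W'$ at mutual distances greater than $su$. Hence $(p,u)$ is rich for each of these balls. A fixed proportion of their centres have the required separation.
\end{proof}

\subsection{End of the proof}
Let $\tau_0=(K,K',h)$, and let $\LL$ be the family of graphs of $Dh(x)$, $x\in K$. If $b>0$, we may assume $\ve<b$. For a triple $\tau=(\tilde K,\tilde K',\tilde h)$, richness refers to $E=\tilde K\times\tilde K'$ and $\Phi(x,y)=\tilde h(x)-y$.

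A \emph{blow-up sequence} consists of triples $\tau_j\to\tau_0$, scales $\rho_j\to0$, and points $z_j$ on the graph of $h_j$ converging to some $z_0=(x_0,y_0)\in K\times K'$. Centre at $z_j$ and dilate by $1/\rho_j$. By (L4), the sets $E_j$ then converge along a subsequence to $\supp\eta$ for some $\eta\in\MM$. The rescaled functions $\Phi_j$ converge to $\Pi_L$, where $L$ is the graph of $Dh(x_0)$.

\smallskip
\emph{Step 1: a rich pair gives a large stable intersection.} Suppose $b>0$, and fix $u<1/2$ as in Proposition \ref{prop:rec}. There are $\rho_0>0$ and an open neighbourhood $\UU$ of $\tau_0$ with the following property. For $\tau\in\UU$, every rich pair $(z,\rho)$ with $\rho\le\rho_0$ admits more than $u^{-b+\ve}$ rich pairs $(z_i,u\rho)$, with $|z_i-z|<C_2\rho$ and mutual distances greater than $10C_2u\rho$. Otherwise, a blow-up sequence of counterexamples would contradict Proposition \ref{prop:rec}.

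Iterate this. The balls $\overline B(z,2C_2\rho)$ are nested and well separated, so they define a Cantor subset of $I(\tau)$. Its Hausdorff dimension is at least $b-\ve$, by the mass distribution principle. Since richness is open, we obtain:
\begin{itemize}
\item[($*$)] if $\tau\in\UU$ has a rich pair with $\rho\le\rho_0$, then $HD(I(\tau'))\ge b-\ve$ for all $\tau'$ near $\tau$.
\end{itemize}

\emph{Step 2: positive dimension gives a rich pair.} Suppose $\tau_j\to\tau_0$ and $AD(I(\tau_j))\to\beta_0>0$. By compactness there are points of $I(\tau_j)$ all of whose neighbourhoods in $I(\tau_j)$ have the full Assouad dimension. We may assume that they converge to a point $z_0$, with tangent graph $L$. Let $\XX$ be the set of limits $\eta$ of all blow-up sequences that use a subsequence of $(\tau_j)$ and have centres tending to $z_0$. This set is $L$-invariant.

We claim that $\beta(\XX,L)\ge\beta_0$. Suppose instead that $\beta(\XX,L)<\beta_1<\beta_0$, and fix $R$ large. By Lemma \ref{lem:growth}(b) and the definition of $\XX$, the following holds for all large $j$, all $z\in I(\tau_j)$ in a fixed neighbourhood of $z_0$, and all small $\rho$. The set $I(\tau_j)\cap B(z,\rho)$ is covered by $R^{\beta_1}$ balls of radius $\rho/R$ centred on $I(\tau_j)$. Iterating, $I(\tau_j)$ has Assouad dimension at most $\beta_1$ near $z_0$. This is a contradiction.

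Proposition \ref{prop:max} now gives $b=\beta(\XX,L)\ge\beta_0>0$. By Lemma \ref{lem:growth}(a), and because $s$ is small, the pair $(0,1)$ is rich for some element of $\XX$. Hence infinitely many $\tau_j$ have a rich pair with $\rho\le\rho_0$.

The inequality $\beta_0\le b$ shows that $AD(I(\tau))\le\max(b,0)+\ve$ near $\tau_0$. The rich pairs and $(*)$ show that no sequence tending to $\tau_0$ can violate both (i) and (ii). This proves the alternative, after shrinking $\UU$.

\smallskip
\emph{Step 3: density.} Let $b>0$, $\tau\in\UU$ and $z\in I(\tau)$. By (L4), after shrinking $\UU$ again, for all small $\rho$ the set $E\cap B(z,\rho/2)$ contains $\gtrsim s^{-D}$ points at mutual distances greater than $s\rho$. Their images under $\Phi$ lie in a ball of radius $O(\rho)$ around $0$. So $\gtrsim s^{-b}$ of these points have images in one set of diameter less than $s\rho$. Let $z_*$ be one of them, and put $\lambda=-\Phi(z_*)=O(\rho)$. Then $(z_*,\rho)$ is rich for $(\tilde K,\tilde K',\tilde h+\lambda)$, and $(*)$ applies. \qed

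\section{Proof of proposition \ref{prop:drift}}\label{sec:drift}

We will find two nearly isometric parts of one scenery whose offsets differ by a small non-zero vector. Both parts will have offset statistics close to $\nu$.

\subsection{The drift}
Fix $\eta\in\XX$ with support $X\times X'$. Let $\chi,\tilde\chi$ be charts of $X$ whose pasts end with the same letter, and let $x,\tilde x$ be their marked points. Go up the same number of generations from both, as long as the letters agree. This gives ancestors $\chi_*,\tilde\chi_*$ whose pasts have the same last letter and different preceding letters. The map $T_1=\tilde\chi_*\circ\chi_*^{-1}$ extends $\tilde\chi\circ\chi^{-1}$ and sends one piece onto the other. Moreover
\begin{equation}\label{eq:T}
T_1(x+p)=\tilde x+T_1'(x)\,\lambda_1\,\phi(p/\lambda_1),
\end{equation}
where $\phi$ is a transition map, $\lambda_1\in\K$, and $\varrho_1=|\lambda_1|$ is comparable to the size of $\chi_*$. If the two pasts are equal, then $T_1$ is affine and we put $\varrho_1=\infty$.

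A \emph{site} is a pair formed by a chart of $X$ and a chart of $X'$, both of size $\approx1$. We denote it by its marked point $z\in X\times X'$. Two sites $z,\tilde z$ with the same last letters define a map $T=T_{z\tilde z}=(T_1,T_2)$ and a number $\varrho=\min(\varrho_1,\varrho_2)$. We consider only pairs with $\varrho<\infty$ and $|DT(z)-\mathrm{Id}|\le1/2$.

On a ball $B(z,c\varrho)$, with $c>0$ a constant, we have $|D^iT|\lesssim_i\varrho^{1-i}$. There, $T$ carries $\supp\eta$ exactly onto the part of $\supp\eta$ in the image of the ball, with Jacobian $|T_1'|^d|T_2'|^{d'}$. The \emph{drift} is
\[
\Delta(p)=\Delta_{z\tilde z}(p)=\pi\big(T(z+p)-\tilde z\big),\qquad p\in P.
\]
We write $\|\cdot\|_R$ for the supremum over $p\in P$ with $|p|\le R$.

\begin{lemma}\label{lem:poly}
There is $r\ge2$, depending only on $K,K',\LL$, such that the Taylor polynomial $q=q_{z\tilde z}$ of $\Delta$ of degree $r$ satisfies
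\[
\|q\|_R\gtrsim R^r\varrho^{1-r},\qquad\|\Delta-q\|_R\lesssim(R/\varrho)\|q\|_R\qquad(R\le c\varrho).
\]
\end{lemma}

\begin{proof}
Choose a unit vector $(u,u')\in P\cap L$ and a unit functional $\ell(x,y)=\re(ax+a'y)$ vanishing on $P+L$. Since $L\in\LL$, the numbers $|u|,|u'|,|a|,|a'|$ are all $\approx1$. Suppose $\varrho=\varrho_1$; the other case is symmetric. By \eqref{eq:T}, for $i\ge2$,
\[
\varrho^{i-1}\frac{d^i}{d\tau^i}\Big|_{\tau=0}\ell\big(\Delta(\tau u,\tau u')\big)=\sigma|u|^ic_i+\sigma'|u'|^i\kappa^{i-1}c_i'.
\]
Here $c\in\JJ(K)$, $c'\in\JJ(K')$, $\sigma,\sigma'\approx1$ and $\kappa=\varrho_1/\varrho_2\in[0,1]$. The pair is separated, so the right side does not vanish for all $i$. All the parameters range over compact sets. Hence there is $r$ such that the right side has modulus $\gtrsim1$ for some $i\le r$. This gives the first inequality. The second follows because the Taylor remainder is $O(R^{r+1}\varrho^{-r})$.
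\end{proof}

Given $\delta\in(0,1)$, call two sites \emph{$R$-close} if $R\le c_1\varrho$ and $\|\Delta\|_R\le\delta$. The constant $c_1\le c$ is chosen so that $\|\Delta-q\|_R\le\|q\|_R/2$ in this range. By Lemma \ref{lem:poly},
\begin{equation}\label{eq:agree}
R\text{-close sites satisfy }\varrho\gtrsim R^{1+1/(r-1)}.
\end{equation}
So a small drift at one scale forces the pasts to agree up to a much larger scale.

\subsection{Good levels}
Put $\gamma=3^{-r}(\beta-\beta')/2$ and $C_1=4(r+1)^4$. Choose $\ve>0$ with
\begin{equation}\label{eq:eps}
(2+16C_1/\gamma)\,\ve<\beta.
\end{equation}
Let $\Lambda$ be large. A \emph{thin set of radius $R$} is a set
\[
\{y:|\pi y|\le R/\Lambda,\ \ y-\pi y\in B,\ \ |q(y-\pi y)|\le\Lambda^{-1}\textstyle\sup_B|q|\},
\]
where $B\subset P$ is a closed ball of radius $R$ and $q\ne0$ is a real polynomial on $P$ of degree at most $r$.

\begin{lemma}\label{lem:thin}
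For $\eta\in\XX$, the part of $\supp\eta$ in a thin set of radius $R$ is covered by $C\Lambda^{\beta+\ve/2-\gamma}$ balls of radius $R/\Lambda$. The constant $C$ does not depend on $\Lambda$, $\eta$ or the thin set.
\end{lemma}

\begin{proof}
Normalize so that $R=1$ and $\sup_B|q|=1$. Put $e_i=\Lambda^{-3^{-i}}$ for $0\le i\le r$. At each point of $B$, some partial derivative of $q$ of order at most $r$ has modulus $\gtrsim1$, and hence larger than $e_r$. At a point with $|q|\le e_0$, let $i+1$ be the least order at which some partial derivative exceeds $e=e_{i+1}$ in modulus. Then some partial derivative $q_1$ of order $i$ satisfies $|q_1|\le e^3$ and $|\nabla q_1|>e$ at this point.

There are boundedly many choices of $i$ and $q_1$, so we fix them. By Taylor's formula, the corresponding points in any ball of radius $e^{3/2}$ lie within $O(e^2)$ of an affine hyperplane of $P$. Now apply Lemma \ref{lem:growth}(b) three times. From scale $1$ to $e^{3/2}$ use the growth $\beta$. From $e^{3/2}$ to $e^2$ use $\beta'$. From $e^2$ to $1/\Lambda$ use $\beta$ again. This gives $C\Lambda^{\beta+\ve/2}e^{(\beta-\beta')/2}$ balls, and $e\le e_r$.
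\end{proof}

Call the $\Lambda^j$-cells \emph{cells of level $j$}, and write $W_j(z)$ for the one containing $z$. Put $R_j=C_0\Lambda^j$. Fix $\Lambda$ larger than the implied constants, with $\Lambda^\ve\ge3$, and so large that each cell of level $j$ contains
\begin{equation}\label{eq:counts}
\begin{gathered}
\text{at most }\Lambda^{D+1}\text{ cells of level }j-1,\\
\text{at most }\Lambda^{\beta+\ve}\text{ of them meeting }\{|\pi|\le R_{j-1}\},\\
\text{at most }\Lambda^{\beta+\ve-\gamma}\text{ of them meeting a given thin set of radius }R_j.
\end{gathered}
\end{equation}
Fix $\delta>0$ so small that $\Lambda^{r+1}\delta\le1$.

Normalize $\nu$ so that $Q=\omega\nu$ is a probability. Define the \emph{weight} of a set $Y$ by $\wt(Y)=\int_Y\omega(\pi y)\,d\eta(y)$, and put $Q_Y=\omega\nu_{\eta,Y}/\wt(Y)$. We measure distances between probabilities by a bounded Lipschitz metric, which is convex and which we take to be at most $1$.

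Consider the $\sigma$-algebra of sets invariant under moving the root within its cell of level $j$. By \eqref{eq:cell}, the conditional measure of $Q$ on this $\sigma$-algebra is $Q_{W_j(t)}$, computed for $\eta=\xi+t$. These $\sigma$-algebras decrease to a trivial one, because $\nu$ is ergodic. By the reverse martingale theorem, $Q_{W_j(t)}\to Q$ almost surely.

Let $\delta_1>0$ be small. Choose $j_0$ such that $\dist(Q_{W_{j_0}(t)},Q)>\delta_1$ has probability less than $\delta_1$. Call a cell $W$ of level $j_0$ \emph{atypical} if $\dist(Q_W,Q)>\delta_1$. Fix $t_0$ with $Q\{|t|\le t_0-1\}>0.9$.

Now take a $Q$-typical point $(\xi,t)$. Put $\eta=\xi+t$ and $W_J=W_J(t)$, and let $\PP$ be the normalized weight on $W_J$. We use the martingale theorem and Lemma \ref{lem:bal}(c). As $J\to\infty$, we have $Q_{W_J}\to Q$, the atypical cells eventually have total $\PP$-measure less than $\delta_1$, and
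\begin{equation}\label{eq:mass}
\wt(W_J)\ge\Lambda^{(\beta-\ve-o(1))J}.
\end{equation}

A cell of level $j$ is \emph{concentrated} if at least half of its weight lies in the union of $\{|\pi|>R_{j-1}\}$ and one thin set of radius $R_j$. Let $j_1>j_0+2$ be an integer to be chosen below, independently of $J$. A level $j$ is \emph{good} for $z\in W_J$ if $j_1<j<J$ and
\begin{enumerate}[label=(G\arabic*)]
\item $W_j(z)$ is not concentrated;
\item the atypical cells in $W_{j+1}(z)$ have total weight at most $\delta_1^{1/2}\wt(W_{j-1}(z))$.
\end{enumerate}
The other levels in $[1,J]$ are \emph{bad}.

\begin{lemma}\label{lem:good}
If $\delta_1$ is small and $J$ is large, then with $\PP$-probability at least $1/4$ a point $z$ satisfies $|\pi z|\le t_0$ and has at most $16\ve J/\gamma$ bad levels.
\end{lemma}

\begin{proof}
For each concentrated cell, choose a thin set as in the definition. At level $j$, divide the points into three classes: those with $|\pi y|>R_{j-1}$, those in the thin set chosen for their cell, and the rest. Let $a_j$ and $b_j$ be the probabilities of the first two classes. By \eqref{eq:counts}, the conditional entropy of the cell of level $j-1$, given the cell of level $j$, is at most
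\[
\big(\beta+2\ve-\gamma b_j+(D+1)a_j\big)\log\Lambda.
\]
Cells of level $0$ have bounded weight. So these entropies, for $1\le j\le J$, add up to at least $\log\wt(W_J)-O(1)$. The average of the $a_j$ tends to $0$, because the measures $Q_{W_J}$ are tight. By \eqref{eq:mass}, the average of the $b_j$ is at most $3\ve/\gamma+o(1)$. Condition (G1) fails with probability at most $2(a_j+b_j)$.

Next consider the ratio of the atypical weight in $W_{j+1}(z)$ to $\wt(W_{j-1}(z))$. By \eqref{eq:counts}, its expectation is at most $\Lambda^{2D+2}\delta_1$. So (G2) fails with probability at most $\Lambda^{2D+2}\delta_1^{1/2}$, which is at most $\ve/\gamma$ for small $\delta_1$.

The expected number of bad levels is therefore at most $8\ve J/\gamma$ for large $J$. Apply Markov's inequality, and note that $\PP\{|\pi z|\le t_0\}>3/4$.
\end{proof}

\subsection{A pair that drifts at a good level}
Let $\zeta>0$ be small in terms of $\Lambda,\delta,\delta_1,j_0$ and $t_0$. By \eqref{eq:agree}, we can choose $j_1>1/\zeta$ so large that $R_{j-1}$-close sites with $j>j_1$ satisfy $R_j\le\zeta\varrho$.

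Take charts $\chi_J$ of $X$ and $\chi_J'$ of $X'$, of size $\lesssim\Lambda^J$, such that the product of their pieces contains $W_J$. Their first descendants of size at most $1$ divide this product into sites. The product of the two pieces of a site has weight $\lesssim1$ and lies in a single cell of level $1$. Lemma \ref{lem:good} thus gives a set of $\gtrsim\wt(W_J)$ sites in $W_J$, each with $|\pi z|\le t_0+\Lambda$ and at most $16\ve J/\gamma$ bad levels.

By the pigeonhole principle we pass to a subset $S$ with three further properties.
\begin{itemize}
\item All its sites have the same bad levels. This costs a factor $2^J$.
\item They lie the same numbers of generations below $\chi_J$ and $\chi_J'$. This costs a factor polynomial in $J$. It implies that distinct sites have $\varrho\lesssim\Lambda^J$.
\item Any two distinct sites are $R_{j_1}$-close and satisfy $|DT(z)-\mathrm{Id}|\le\zeta$ and $|\pi z-\pi\tilde z|\le\zeta$. For this it suffices to fix long enough final words of the pasts, and to fix $\pi z$ and the linear parts of the charts with enough precision. The cost does not depend on $J$.
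\end{itemize}
By \eqref{eq:mass}, we have $\#S\ge\Lambda^{(\beta-2\ve-o(1))J}$. If two sites of $S$ are $R_{j-1}$-close and $j>j_1$, Lemma \ref{lem:poly} gives
\begin{equation}\label{eq:next}
|DT-\mathrm{Id}|\lesssim\zeta\ \text{ on }B(z,3R_j),\qquad\|q\|_{2R_j}\lesssim\Lambda^r\delta,\qquad\|\Delta-q\|_{2R_j}\lesssim\zeta\Lambda^r\delta.
\end{equation}

\begin{claim}
For large $J$ there are a good level $j$ and two $R_{j-1}$-close sites of $S$ with $\|\Delta\|_{R_j}>\delta$.
\end{claim}

\begin{proof}
Suppose not. We construct sets $S=S_{j_1}\supset S_{j_1+1}\supset\dots\supset S_J$ such that the sites of $S_j$ are pairwise $R_j$-close. At a good level we can take $S_j=S_{j-1}$.

At a bad level, fix $z_*\in S_{j-1}$, and put $q_{z_*z_*}=\Delta_{z_*z_*}=0$. The polynomials $q_{z_*z}$, $z\in S_{j-1}$, have norm $\lesssim\Lambda^r\delta$ in a space of dimension at most $4(r+1)^3$. So there is $S_j\subset S_{j-1}$, of proportion at least $\Lambda^{-C_1}$, on which these polynomials differ by at most $\delta/2$ in the norm $\|\cdot\|_{2R_j}$.

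Let $z,\tilde z\in S_j$, and let $p'\in P$ with $|p'|\le R_j$. By \eqref{eq:next} there is $p\in P$ with $|p|\le2R_j$ and
\[
T_{z_*z}(z_*+p)=z+p'+\Delta_{z_*z}(p).
\]
Apply $T_{z\tilde z}$ and use $T_{z\tilde z}\circ T_{z_*z}=T_{z_*\tilde z}$. We get
\[
\Delta_{z\tilde z}(p')=\Delta_{z_*\tilde z}(p)-\Delta_{z_*z}(p)+O(\zeta\Lambda^r\delta).
\]
Hence $\|\Delta_{z\tilde z}\|_{R_j}\le\delta$, as required.

In the end $\#S_J\ge\Lambda^{(\beta-2\ve-16C_1\ve/\gamma-o(1))J}$, which exceeds $1$ by \eqref{eq:eps}. Two distinct sites of $S_J$ satisfy $\varrho\gtrsim\Lambda^{J(1+1/(r-1))}$ by \eqref{eq:agree}. They also satisfy $\varrho\lesssim\Lambda^J$. This is impossible for large $J$.
\end{proof}

\subsection{The new invariance}
Let $z,\tilde z$ and $j$ be given by the claim, and put $W=W_j(z)$. Write $y\in W$ as $y=z+p+e$ with $p\in P$ and $e\in P^\perp$. By \eqref{eq:next},
\begin{equation}\label{eq:shift}
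\pi Ty-\pi y=\Delta(p)+O\big(\zeta(|\pi y|+t_0+\Lambda)\big).
\end{equation}
Since $|\Delta(p)|\lesssim1$, the map $T$ changes weights on $W$ by a bounded factor. Since $T$ is nearly an isometry, we have $W_{j-1}(\tilde z)\subset T(W)\subset W_{j+1}(\tilde z)$. The level $j$ is good for both $z$ and $\tilde z$. So (G2) shows that atypical cells make up a proportion at most $\delta_1^{1/2}$ of the weight of $W$, and also of $T(W)$.

Divide $W$ into cells $Y$ of level $j_0+1$. Each $T(Y)$ is a union of cells of level $j_0$. We use Markov's inequality and the convexity of the metric. Outside a family of cells $Y$ carrying a proportion $O(\delta_1^{1/4})$ of the weight of $W$, we have
\begin{equation}\label{eq:typ}
\dist(Q_Y,Q)\le2\delta_1^{1/4},\qquad\dist(Q_{T(Y)},Q)\le2\delta_1^{1/4}.
\end{equation}

Some real component of $q_{z\tilde z}$ has supremum $\gtrsim\delta$ on the ball of radius $R_j$. Apply (G1) to the thin set it defines, and use \eqref{eq:next}. More than half of the weight of $W$ then lies at points with $|\Delta(p)|\gtrsim\delta/\Lambda$. So some cell $Y$ satisfying \eqref{eq:typ} contains such a point $y_0$.

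By \eqref{eq:typ}, the cell $Y$ also contains a point with $|\pi y|\le t_0$. Hence $|\pi y_0|\le t_0+R_{j_0+1}$. As $\zeta$ is small, \eqref{eq:shift} shows that $v=\pi Ty_0-\pi y_0$ satisfies
\begin{equation}\label{eq:v}
\delta/\Lambda\lesssim|v|\lesssim\Lambda^r\delta.
\end{equation}

Now let $\delta_1\to0$, choosing $\zeta$ each time so that $\zeta R_{j_0+1}\to0$. Uniformly for $y\in Y$, the vector $\pi Ty-\pi y-v$ tends to $0$ and the Jacobian of $T$ tends to $1$. The distance in $\MM$ between $\eta-Ty$ and $\eta-y$ also tends to $0$, since $T$ is nearly a translation on a large ball around $y$. So for every continuous $F$ with compact support,
\[
\int F\,d\nu_{\eta,T(Y)}=\int F(\xi,t+v)\,d\nu_{\eta,Y}(\xi,t)+o(\wt(Y)).
\]
By \eqref{eq:typ}, both $\nu_{\eta,Y}/\wt(Y)$ and $\nu_{\eta,T(Y)}/\wt(T(Y))$ tend vaguely to $\nu$. The ratio of the two weights is $\approx1$. Passing to a subsequence, we obtain a vector $v$ satisfying \eqref{eq:v} such that the translate of $\nu$ by $v$ is a positive multiple of $\nu$.

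The vectors with this last property form a closed subgroup of $P^\perp$. Since $\delta$ can be arbitrarily small, this subgroup is not discrete, so it contains a line $V$. The multiplier is a continuous homomorphism from $V$ to the positive reals. If it were not trivial, $\nu\{|t|\le R\}$ would grow exponentially, contradicting $\ex(\nu)<D$. Hence $\nu$ is invariant along $V$. \qed

\section{Proof of theorem \ref{thm:generic}}\label{sec:generic}

Let $r\ge4$ be a multiple of $4$. Let $I_1$ and $I_2$ be the sets of integers in $(r/4,r/2]$ and $(r/2,r]$, and put $I=I_1\cup I_2$. Consider the following conditions, which together imply that the pair is separated.
\begin{enumerate}[label=(S\arabic*)]
\item No $c\in\JJ(K)\cup\JJ(K')$ vanishes identically on $I_1$ or on $I_2$.
\item There are no $c\in\JJ(K)$, $c'\in\JJ(K')$ and $\sigma,\kappa>0$ with $c_i=\sigma\kappa^ic_i'$ for all $i\in I$.
\end{enumerate}

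For each $r$, the set of pairs satisfying both conditions is open. Indeed, by (L3) the compact sets $\JJ(K)|_I$ and $\JJ(K')|_I$ vary continuously with the pair. So (S1) is open, and on a neighbourhood of the pair the norms of $c|_{I_1}$, $c|_{I_2}$, $c'|_{I_1}$ and $c'|_{I_2}$ are bounded above and below. Suppose that a relation as in (S2) holds for a pair in this neighbourhood. Comparing the norms on $I_1$ and $I_2$ bounds $\kappa$ away from $0$ and $\infty$, and then does the same for $\sigma$. Thus a sequence of such relations would have a limit, which proves openness.

For density we may assume, when $\K=\C$, that the expanding maps are holomorphic near the Cantor sets. By \cite[\S2.5]{AMZ}, such sets are $C^\infty$ dense among the non-essentially real ones, and being non-essentially real is an open condition.

An element of $\JJ(K)$ is determined by the \emph{data} consisting of $\tb$, $\ttb$, the itinerary of $x$, and $a,u$. Put $m_K=3\log\#\A/\log\mu+2$. By (L3), for each $k$ the data fall into $O(\mu^{km_K})$ classes on which $c|_I$ varies by $O_r(\mu^{-k})$. This is uniform near $K$. In particular, $\JJ(K)|_I$ has upper box dimension at most $m_K$, a bound that does not depend on $r$.

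\begin{lemma}\label{lem:pert}
Suppose $\mu^{r/4}>10$. Let $\mathcal B\subset\R^I$ be a countable union of bounded sets of upper box dimension less than $\#I-m_K$. Then there is $\tilde K$, arbitrarily close to $K$ in $C^\infty$, such that $\JJ(\tilde K)|_I$ does not meet $\mathcal B$.
\end{lemma}

\begin{proof}
Fix a large $m$. For each admissible word $\ua=(a_{-1},a_0,\dots,a_m)$, choose a point $x_{\ua}$ in the cylinder of $K$ given by $(a_0,\dots,a_m)$. On a small neighbourhood of this cylinder, add to the branch $f_{(a_{-1},a_0)}$ the polynomial
\[
\sum_{i\in I}\omega_{\ua,i}\,(x-x_{\ua})^i/i!,\qquad\omega_{\ua,i}\in\K.
\]
Extend by cut-off functions. For small $\omega$ this defines a smooth conformal Cantor set $K^\omega$, which tends to $K$ in $C^\infty$ as $\omega\to0$. We claim that, for each choice of data, the map $\omega\mapsto c|_I$ is a submersion at $\omega=0$, with uniform bounds.

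Write $f_j=f_{(\theta_{-j},\theta_{-j+1})}$, $x_0=x$ and $x_j=f_j(x_{j-1})$. Put $\lambda_0=1$ and $\lambda_j=(f_j\circ\dots\circ f_1)'(x)$. The chain rule gives
\[
(k_x^{\tb})^{(i)}(x)=\sum_{j\ge1}\frac{f_j^{(i)}(x_{j-1})}{f_j'(x_{j-1})}\,\lambda_{j-1}^{\,i-1}+\cdots.
\]
The dots stand for a geometrically convergent series involving only derivatives of the branches of order less than $i$. Similarly, $\phi^{(i)}(0)$ equals $(k_x^{\ttb})^{(i)}(x)-(k_x^{\tb})^{(i)}(x)$ plus terms of lower order.

Let $\ua$ consist of $\tilde\theta_{-1}$ followed by the first $m+1$ letters of the itinerary of $x$, and differentiate with respect to $\omega_{\ua,i}$. The points $x_j$, and the derivatives of order less than $i$ at these points, vary at a rate $O(\mu^{-m})$. Here and in the rest of this paragraph, the constants do not depend on $m$. Thus the matrix of the derivatives $\partial\phi^{(i')}(0)/\partial\omega_{\ua,i}$, for $i,i'\in I$, is bounded and is triangular up to $O(\mu^{-m})$.

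Consider a diagonal entry, and put $f=f_{(\tilde\theta_{-1},\theta_0)}$. The first term of the series for $\ttb$ contributes $1/f'(x)$. The first term for $\tb$ is not affected, since $\theta_{-1}\ne\tilde\theta_{-1}$. A later term of either series contributes to leading order only if it uses the branch $f$ on the same cylinder. The total of these contributions has modulus at most
\[
\frac2{|f'(x)|}\sum_{j\ge1}\mu^{-j(i-1)}+O(\mu^{-m})<\frac1{2|f'(x)|}.
\]
So for large $m$ the matrix is invertible, uniformly in the data. Since $c_i=\re(au^i\phi^{(i)}(0))$, the claim follows.

Fix such an $m$. Differentiating the same series again shows that the second derivatives in $\omega$ are bounded, uniformly in the data. So on a small ball of parameters, the $\omega$ for which given data send $c|_I$ into a given ball of radius $\rho$ have measure $O(\rho^{\#I})$. Take $\rho$ comparable to $\mu^{-k}$. Sum over the $O(\rho^{-m_K})$ classes of data and over a covering of one of the sets forming $\mathcal B$ by balls of radius $\rho$. The sum tends to $0$ as $k\to\infty$. Hence almost every small $\omega$ has the required property.
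\end{proof}

Choose $r$ so large that $r/4>m_K+m_{K'}+2$ and the lemma applies to both Cantor sets. Let $\mathcal B_0$ be the union of the subspaces $\{c|_{I_1}=0\}$ and $\{c|_{I_2}=0\}$, which have codimension at least $r/4$. First perturb $K'$ so that $\JJ(K')|_I$ avoids $\mathcal B_0$. The set
\[
\mathcal B_1=\{(\sigma\kappa^ic_i')_{i\in I}:c'\in\JJ(K'),\ \sigma,\kappa>0\}
\]
is then a countable union of sets of upper box dimension at most $m_{K'}+2$. Now perturb $K$ so that $\JJ(K)|_I$ avoids $\mathcal B_0\cup\mathcal B_1$. The resulting pair satisfies (S1) and (S2). The union over $r$ of the open sets defined by these conditions is therefore dense. \qed

\begin{thebibliography}{99}

\bibitem{AL} D. Aldous and R. Lyons, Processes on unimodular random networks, \emph{Electron. J. Probab.} 12 (2007).

\bibitem{ARW} A. Algom, F. Rodriguez Hertz and Z. Wang, Absolutely continuous convolutions and projections of fractal measures, arXiv:2609.36035.

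\bibitem{AM} H. Ara\'ujo and C. G. Moreira, Stable intersections of conformal Cantor sets, arXiv:1910.03715.

\bibitem{AMZ} H. Ara\'ujo, C. G. Moreira and A. Zamudio Espinosa, Stable intersections of conformal regular Cantor sets with large Hausdorff dimensions, arXiv:2102.07283.

\bibitem{BKT} B. B\'ar\'any, I. Kolossv\'ary and S. Troscheit, On exponential separation of analytic self-conformal sets on the real line, arXiv:2509.07888.

\bibitem{BF} T. Bedford and A. M. Fisher, Ratio geometry, rigidity and the scenery process for hyperbolic Cantor sets, \emph{Ergodic Theory Dynam. Systems} 17 (1997).

\bibitem{B} G. Buzzard, Infinitely many periodic attractors for holomorphic maps of 2 variables, \emph{Ann. of Math.} 145 (1997).

\bibitem{F1} H. Furstenberg, Intersections of Cantor sets and transversality of semigroups, in \emph{Problems in Analysis}, Princeton University Press, 1970.

\bibitem{F2} H. Furstenberg, Ergodic fractal measures and dimension conservation, \emph{Ergodic Theory Dynam. Systems} 28 (2008).

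\bibitem{L} E. Lindenstrauss, Invariant measures and arithmetic quantum unique ergodicity, \emph{Ann. of Math.} 163 (2006).

\bibitem{Mat} P. Mattila, \emph{Geometry of Sets and Measures in Euclidean Spaces}, Cambridge University Press, 1995.

\bibitem{MMO} C. T. McMullen, A. Mohammadi and H. Oh, Geodesic planes in hyperbolic 3-manifolds, \emph{Invent. Math.} 209 (2017).

\bibitem{MO} A. Mohammadi and H. Oh, Classification of joinings for Kleinian groups, \emph{Duke Math. J.} 165 (2016).

\bibitem{MY} C. G. Moreira and J.-C. Yoccoz, Stable intersections of regular Cantor sets with large Hausdorff dimensions, \emph{Ann. of Math.} 154 (2001).

\bibitem{MZ} C. G. Moreira and A. Zamudio, Scale recurrence lemma and dimension formula for Cantor sets in the complex plane, \emph{Ergodic Theory Dynam. Systems}.

\bibitem{N} S. Newhouse, The abundance of wild hyperbolic sets and non-smooth stable sets for diffeomorphisms, \emph{Publ. Math. IH\'ES} 50 (1979).

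\bibitem{PT} J. Palis and F. Takens, \emph{Hyperbolicity and Sensitive Chaotic Dynamics at Homoclinic Bifurcations}, Cambridge University Press, 1993.

\bibitem{R} M. Ratner, Horocycle flows, joinings and rigidity of products, \emph{Ann. of Math.} 118 (1983).

\bibitem{S} P. Shmerkin, On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions, \emph{Ann. of Math.} 189 (2019).

\bibitem{W} M. Wu, A proof of Furstenberg's conjecture on the intersections of $\times p$- and $\times q$-invariant sets, \emph{Ann. of Math.} 189 (2019).

\end{thebibliography}

\end{document}
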